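\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\fp}{\mathbb{F}}
\newcommand{\zp}{\mathbb{Z}}
\newcommand{\kp}{\mathbb{K}}
\newcommand{\ap}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\deg_\infty}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\rk}{rk}

\title[Bivariate factorization in almost linear time]{Convex-dense factorization of bivariate polynomials in almost linear time}
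\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We factor any polynomial $F\in\fp_q[x,y]$ whose Newton polygon has volume $V$ with an expected $\Oc(V^{1+\eps}\log^{2+\eps}q)$ bit operations, plus the factorization of a univariate content. No non degeneracy hypothesis is needed. In total degree $n$, this lowers the exponent of $n$ from $3$ to $2+\eps$. Over any field of characteristic zero or large enough, we reduce to univariate factorization with an expected $\Ot(V+w^\omega)$ field operations, where $w=\Oc(\sqrt V)$ is the lattice width of the polygon. The proof recombines the points cut out by a random auxiliary curve, using a small linear system that can be written down in almost linear time.
\end{abstract}

\maketitle

\section{Introduction}

The fastest algorithms for factoring $F\in\kp[x,y]$ proceed by lifting and recombination. They factor $F(0,y)$, lift the result to $\kp[[x]][y]$, and find by linear algebra which local factors belong together \cite{BHKS,BLSSW,Le06,Le10}. Lifting is softly linear, and recombination is the bottleneck. For bidegree $(d_x,d_y)$ with $d_y\le d_x$, the best general bounds we know of are due to Lecerf \cite{Le10}: $\Ot(d_xd_y^{\omega})$ operations deterministically and $\Ot(d_xd_y^2)$ with randomization, plus univariate factorization. Here $\omega$ is the exponent of matrix multiplication. Over finite fields, an almost linear cost is known on average over all inputs \cite{GL,BLSSW}, but the worst case exponent in the input size has remained $3/2$.

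\smallskip
We use the convex-dense representation, in which $F$ is given by one coefficient for each lattice point of its Newton polygon $N(F)$. We assume that the volume $V$ of $N(F)$ is positive, so that the input has size $\Theta(V)$. Let $w$ be the \emph{lattice width} of $N(F)$, that is, the smallest length of its image under a nonzero integer linear form. One has $w=\Oc(\sqrt V)$. Berthomieu and Lecerf \cite{BL} reduce this setting to the dense one, which turns the bounds above into $\Ot(w^{\omega-1}V)$ and $\Ot(wV)$. Weimann \cite{We25} gives a deterministic algorithm of cost $\Ot(r_0^{\omega-1}V)$, where $r_0\le w$ is the minimal lattice length of a lower boundary of $N(F)$. It requires $F$ to be \emph{non degenerate}: the edge polynomials along that boundary must be separable.

Over finite fields, we remove both this hypothesis and the factor $r_0^{\omega-1}$, at the price of randomization and of a factor $V^\eps$.

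\subsubsection*{Complexity model.}
Over a general field $\kp$ of characteristic $p\ge0$ we count operations in $\kp$, including the choice of a random element in a finite subset. Over $\fp_q$ we count bit operations on a RAM. We do not count the monomial change of coordinates of \cite{BL}, which acts only on exponents. A Las Vegas algorithm always returns a correct answer, and its cost is an expectation. The notation $\Ot$ hides logarithmic factors. We use freely the softly linear algorithms of \cite{GG} for products, divisions, univariate gcds, evaluation, interpolation, partial fractions and Hensel lifting. We fix a feasible exponent $2<\omega\le5/2$, which exists over every field \cite{CW}.

\subsection{Almost linear factorization over finite fields}

\begin{thm}\label{thm:finite}
Let $\eps>0$. There is a Las Vegas algorithm which computes the irreducible factorization of any $F\in\fp_q[x,y]$ with
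$$
\Oc(V^{1+\eps}\log^{2+\eps}q)
$$
bit operations, plus the factorization of one univariate polynomial $F_0$ of degree $\Oc(V/w)$.
\end{thm}

The polynomial $F_0$ is the content of $F$ after a monomial change of coordinates. It is constant unless $F$ has a factor whose Newton polygon is a segment. It has to appear in the statement, because factoring $(1+y)F_0(x)$ amounts to factoring $F_0$. By \cite{KU}, its cost is absorbed as soon as $V=\Oc(w^3)$. In particular:

\begin{cor}\label{cor:dense}
A polynomial of total degree $n$ in $\fp_q[x,y]$ can be factored by a Las Vegas algorithm with $\Oc(n^{2+\eps}\log^{2+\eps}q)$ bit operations, all univariate factorizations included.
\end{cor}

The exponents of $V$ and $n$ are optimal up to $\eps$, since the input must be read.

\subsection{Other fields}

\begin{thm}\label{thm:general}
Suppose that $p=0$ or $p>216V$. The irreducible factorization of any $F\in\kp[x,y]$ can be computed with
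\begin{enumerate}
\item $\Ot(V+w^\omega)\subset\Ot(V^{\omega/2})$ operations in $\kp$ by a Las Vegas algorithm, or
\item $\Ot(wV)$ operations in $\kp$ by a deterministic algorithm,
\end{enumerate}
plus the factorization of $F_0$ and of univariate polynomials of degree sum $\Oc(w)$.
\end{thm}

The first bound is softly linear when $V\ge w^\omega$. In characteristic zero, the recent preprint \cite{OAI} allows any $\omega>9/4$, which gives $\Oc(V^{9/8+\eps})$ for all polygons. The second bound is Lecerf's randomized one, obtained without randomness.

\begin{ex}
Let $N(F)$ be the triangle of total degree $n$, so that $r_0=w=n$. The costs compare as follows.
\begin{itemize}
\item Deterministic: $\Ot(n^{\omega+1})$ in \cite{Le10,We25}, against $\Ot(n^3)$ in Theorem \ref{thm:general}.
\item Randomized: $\Ot(n^3)$ in \cite{Le10}, against $\Ot(n^\omega)$ in Theorem \ref{thm:general} and $\Oc(n^{2+\eps})$ over a fixed finite field.
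\end{itemize}
\end{ex}

\begin{ex}\label{ex:thin}
For the polygon $\Conv((0,2),(2n,0),(0,2n),(2n,2n))$ of \cite[Example 1]{We25}, one has $r_0\le2$ and $w=\Theta(n)$. The algorithm of \cite{We25} costs $\Ot(n^2)$ on non degenerate inputs and does not apply to the others. Theorem \ref{thm:finite} gives $\Oc(n^{2+\eps})$ for all inputs over a fixed finite field, while Theorem \ref{thm:general} only gives $\Ot(n^\omega)$.
\end{ex}

\subsection{Main lines of the proofs}
Let $C$ be the curve $F=0$. Recombination asks how the points of $C$ on the line $x=0$ are distributed among the components of $C$. We replace this line by an auxiliary curve $Q=0$, which meets $C$ in $s$ closed points.

\smallskip
$\bullet$ The residue theorem gives about $V$ linear equations in $s$ unknowns. We retain $\Oc(s)$ of them, namely consecutive coefficients of a single random rational function, and compute them all at once. A vector is unlikely to satisfy them unless it interpolates a function on $C$ of controlled degree (Proposition \ref{prop:dicho}).

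$\bullet$ This function is constant if $p$ is zero or large (Proposition \ref{prop:large}). Over a finite field, $\Oc(s)$ more equations force it to be fixed by Frobenius (Proposition \ref{prop:frob}).

$\bullet$ What remains is the cost $s^\omega$ of linear algebra. Over a finite field, we remove the small factors of $F$ and choose $Q$ at random, meeting $C$ in about $V^{3/5}$ geometric points. We prove that these form only $s=\Ot(V^{2/5})$ Galois orbits (Proposition \ref{prop:few}). Both $s^\omega$ and the cost of finding the orbits then fit in the bound.

\begin{rem}
Several ingredients are not new. Linear recombination by traces and logarithmic derivatives is developed in \cite{BHKS,BLSSW,Le06,Le10}. The use of residues and of locally constant functions goes back to \cite{Du,We10}. Our Frobenius equations play the role of Niederreiter's operator \cite{Ni} in \cite{Le10}. Small factors are found by Kaltofen's method \cite{Ka}. We depend on the modular composition of Kedlaya and Umans \cite{KU}, as do the almost linear algorithms for bivariate elimination (see \cite{Vi}). Restricting the recombination equations to random lines was proposed in \cite{BLSSW,Le06}, with an announced cost $\Oc(n^\omega)$ in total degree $n$. To our knowledge this estimate was later corrected to $\Ot(n^3)$, see the errata in \cite{Le07}.
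\end{rem}

\begin{rem}
One would like a softly linear reduction to univariate factorization over every field, and we do not obtain it. Over an algebraically closed field all orbits are single points, and we do not know how to avoid the term $w^\omega$. As Example \ref{ex:thin} shows, the bound of \cite{We25} remains better in characteristic zero for non degenerate inputs with very small $r_0$. Infinite fields of small characteristic are not covered. Finally, Theorem \ref{thm:finite} is an asymptotic result, and we make no claim about its practical speed.
\end{rem}

\subsection{Organisation of the paper}
Section \ref{sec:recomb} treats recombination along an auxiliary curve. Section \ref{sec:finite} constructs a good curve over a finite field and gives the resulting algorithm. Section \ref{sec:proofs} deduces the theorems.

\section{Recombination along an auxiliary curve}\label{sec:recomb}

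In Sections \ref{sec:recomb} and \ref{sec:finite}, the polynomial $F=\sum_{k=0}^d f_k(x)y^k$ is primitive and separable with respect to $y$, of degree $d\ge1$. We fix an integer $d_x\ge\max(d,\deg_xF)$. Subscripts $x$ and $y$ on a polynomial denote partial derivatives.

\subsection{The recombination problem}
Let $F_1,\dots,F_\rho$ be the irreducible factors of $F$. The algebra
$$
\ap=\kp(x)[y]/(F)=L_1\times\dots\times L_\rho
$$
is a product of function fields, and we denote by $\Tr$ its trace to $\kp(x)$. A place of $\ap$ is a place of one of the $L_j$. It is \emph{finite} if $x$ is regular there, and \emph{infinite} otherwise. For $z\in\ap$, we write $\di z\le k$ if $z/x^k$ is regular at all infinite places. This implies $\di\Tr(z)\le k$. For $\phi\in\kp(x)$, we denote by $\{\phi\}$ its proper part, defined by $\phi-\{\phi\}\in\kp[x]$ and $\di\{\phi\}<0$.

As $F$ need not be monic, we work with the Horner polynomials
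$$
E_v=\sum_{k>v}f_ky^{k-v-1},\qquad 0\le v<d.
$$

\begin{lem}\label{lem:horner}
Each $E_v$ is regular at all finite places and satisfies $\di E_v\le d_x$. The bases $(E_v)$ and $(y^v/F_y)$ of $\ap$ are dual for the trace, that is,
\begin{equation}\label{eq:euler}
zF_y=\sum_{v}\Tr(zE_v)\,y^v\qquad\text{for all } z\in\ap.
\end{equation}
This identity remains true after any extension of the scalar field $\kp(x)$.
\end{lem}

\begin{proof}
We claim that $\ord_PE_v\ge\min_k\ord_Pf_k$ at every place $P$. This is clear if $y$ is regular at $P$. Otherwise it follows from $E_v=-\sum_{k\le v}f_ky^{k-v-1}$. Since $F(x,Z)/(Z-y)=\sum_vE_vZ^v$ in $\ap[Z]$, equation \eqref{eq:euler} is Lagrange interpolation at the roots of $F$.
\end{proof}

\begin{defi}\label{def:adm}
A polynomial $Q\in\kp[x,y]$ is \emph{admissible of weight} $m\ge1$ if:
\begin{enumerate}[(a)]
\item $Q/x^m$ is regular and nonzero at every infinite place;
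\item at every finite place $P$ with $\ord_PQ>0$, we have $\ord_PQ=1$, $\ord_Py\ge0$ and $\ord_PF_y=0$.
\end{enumerate}
\end{defi}

Fix such a $Q$, and let $P_1,\dots,P_s$ be its zeros. They are finite by (a), and unramified over $\kp(x)$ by (b) and Hensel's lemma. Let $\pi_i\in\kp[x]$ be the monic prime below $P_i$. Since $Q$ has a pole on each $L_j$, it has a zero on each $L_j$. Hence the space
$$
W=\{\mu\in\kp^s\ :\ \mu_i=\mu_{i'}\text{ whenever $P_i$ and $P_{i'}$ are places of the same }L_j\}
$$
has dimension $\rho$, and its reduced echelon basis gives the partition of the $P_i$ into components. Our goal is to compute $W$. For $\mu\in W$, we denote by $c_\mu\in\kp^\rho\subset\ap$ the element with value $\mu_i$ at $P_i$.

Given $z\in\ap$, take its trace from the completion of $\ap$ at $P_i$ to the completion of $\kp(x)$ at $\pi_i$. Let $T_i(z)$ be the polar part of the result, a proper rational function whose denominator is a power of $\pi_i$. For $\mu\in\kp^s$ we put $T_\mu=\sum_i\mu_iT_i$. This map is $\kp$-linear and satisfies
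\begin{equation}\label{eq:linear}
T_\mu(bz)=\{b\,T_\mu(z)\}\qquad\text{for all }b\in\kp[x].
\end{equation}

\begin{lem}\label{lem:residue}
Let $\mu\in W$. If $z$ has no finite pole outside $P_1,\dots,P_s$ and $\di z<0$, then $T_\mu(z)=\Tr(c_\mu z)$.
\end{lem}

\begin{proof}
The trace is the sum of the local traces, and a regular element has a regular local trace. So both sides have the same polar part at each prime of $\kp[x]$. Both are proper, hence they are equal.
\end{proof}

\subsection{A small system of equations}\label{ssec:system}
Fix integers $t,M,N$ such that
\begin{equation}\label{eq:param}
1\le t\le\min(M,N)\qquad\text{and}\qquad Nm\ge M+d_x+t.
\end{equation}
Let $\Bc$ be the space of vectors $B=(B_0,\dots,B_{d-1})\in\kp[x]^d$ with entries of degree less than $M$. We put
$$
z_B=Q^{-N}\sum_vB_vE_v\in\ap.
$$
Let $\Phi_B$ be the $t\times s$ matrix whose $i$-th column lists the coefficients of $x^{-1},\dots,x^{-t}$ in the expansion of $T_i(z_B)$ at infinity. It depends linearly on $B$. Lemma \ref{lem:horner} and \eqref{eq:param} give $\di z_B\le-t-1$, so Lemma \ref{lem:residue} yields
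\begin{equation}\label{eq:true}
T_\mu(z_B)=\Tr(c_\mu z_B)\quad\text{and}\quad\Phi_B\mu=0\qquad\text{for all }\mu\in W,\ B\in\Bc.
\end{equation}
The next result describes the vectors that a random $\Phi_B$ may fail to exclude.

\begin{prop}\label{prop:dicho}
Let $\mu\in\kp^s$ and $\tau_v=T_\mu(E_v/Q^N)$. Suppose that the linear map $\Bc\to\kp^t$, $B\mapsto\Phi_B\mu$, is not surjective. Then there is a nonzero $b\in\kp[x]$ of degree less than $t$ such that, with
\begin{equation}\label{eq:h}
h=\frac{Q^N}{bF_y}\sum_v\{b\tau_v\}\,y^v\in\ap,
\end{equation}
the following properties hold:
\begin{enumerate}
\item $\di\{b\tau_v\}\le-M-1$ for all $v$;
\item $\ord_{P_i}(h-\mu_i)>N-t$ for all $i$;
\item $T_\mu(z_B)=\Tr(hz_B)$ for every $B\in\Bc$ such that $\Phi_B\mu=0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:linear} we have $T_\mu(z_B)=\{\sum_vB_v\tau_v\}$. Choose a nonzero linear form $(b_0,\dots,b_{t-1})$ vanishing on the image of the map, and let $b=\sum_ub_ux^u$. Then the coefficient of $x^{-1}$ in $\sum_vB_vb\tau_v$ is zero for all $B\in\Bc$. Letting $B$ run over the monomial basis of $\Bc$ gives (1).

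By Lemma \ref{lem:horner} and \eqref{eq:linear},
\begin{equation}\label{eq:trh}
\Tr(bhE_v/Q^N)=\{b\tau_v\}=T_\mu(bE_v/Q^N).
\end{equation}
Fix $i$ and extend scalars to the completion of $\kp(x)$ at $\pi_i$. Then $\ap$ becomes the product of its completions at the places above $\pi_i$. Let $\tilde\mu$ be the element of this product equal to $\mu_{i'}$ at each $P_{i'}$ above $\pi_i$, and to $0$ at the other places. Put $z=b(h-\tilde\mu)/Q^N$. By \eqref{eq:trh} and the definition of $T_\mu$, all the $\Tr(zE_v)$ are regular at $\pi_i$. By \eqref{eq:euler} and Definition \ref{def:adm}(b), $z$ is therefore regular at $P_i$. As $P_i$ is unramified, $\ord_{P_i}b\le\deg b<t$, and (2) follows.

Finally, let $\eta=T_\mu(z_B)-\Tr(hz_B)$. By \eqref{eq:trh} we have $b\Tr(hz_B)=\sum_vB_v\{b\tau_v\}$. This is congruent to $bT_\mu(z_B)$ modulo $\kp[x]$, so $b\eta$ is a polynomial. By (1), $\di b\Tr(hz_B)\le-2$. If $\Phi_B\mu=0$, we also have $\di bT_\mu(z_B)\le(t-1)-(t+1)=-2$. Hence $b\eta=0$.
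\end{proof}

The simplest auxiliary curve is a line. Suppose that $F(0,y)$ is separable of degree $d$. Then $F=f_d\prod_i\F_i$, where the \emph{local factors} $\F_i\in\kp[[x]][y]$ are monic and lift the irreducible factors of $F(0,y)$. The polynomial $Q=x$ is admissible of weight $1$, and its zeros correspond to the $\F_i$.

\begin{lem}\label{lem:fiber}
Suppose that $F(0,y)$ is separable of degree $d$ and given in factored form.
\begin{enumerate}
\item For $Q=x$ and $B\in\Bc$, we can compute all the $T_i(z_B)$ with $\Ot(Nd)$ operations.
\item Given a partition of the local factors, we can decide whether it comes from a factorization of $F$ in $\kp[x,y]$, and if so compute it, with $\Ot(d_xd)$ operations.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The polynomial $G=\sum_vB_vE_v$ is the polynomial part in $y$ of $F\sum_vB_vy^{-v-1}$, so it costs one product. Compute the $\F_i$ modulo $x^N$ and reduce $G$ by a remainder tree. The local trace of $G$ is the coefficient of $y^{\deg\F_i-1}$ in $G\,\partial_y\F_i\bmod\F_i$.

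(2) For each block $I$, compute the primitive part of $f_d\prod_{i\in I}\F_i\bmod x^{d_x+1}$. If $I$ comes from a divisor of $F$, this is that divisor up to a constant. Check that the $x$-degrees add up to $\deg_xF$, and then compare the product with $F$.
\end{proof}

\subsection{Characteristic zero or large}
In this subsection we assume that $p=0$ or $p>4d_xd$, and that $F(0,y)$ is separable of degree $d$. We take
$$
Q=x,\qquad 1\le t\le d_x,\qquad N=9d_x,\qquad M=8d_x-t.
$$

\begin{prop}\label{prop:large}
If $B\mapsto\Phi_B\mu$ is not surjective, then $\mu\in W$.
\end{prop}

\begin{proof}
Take $b$ and $h$ as in Proposition \ref{prop:dicho}. By its first point, $h=G/(bF_y)$ with $G\in\kp[x,y]$, $\deg_yG<d$ and $\deg_xG\le N-M-1<2d_x$. If $h$ is algebraic over $\kp$ on $L_j$, the second point shows that it equals a constant $c_j\in\kp$ there, and that $\mu_i=c_j$ for all $P_i$ on $L_j$. So it suffices to show that the set $J$ of the remaining indices $j$ is empty. Suppose not.

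Write $F=\bar F\hat F$ with $\bar F=\prod_{j\in J}F_j$, of degree $\bar d$ in $y$. The polynomial $G-b\sum_{j\notin J}c_j(F/F_j)\partial_yF_j$ is divisible by $\hat F$. Call $\bar G$ the quotient, and let $H=b\bar F_y$. Then $h=\bar G/H$ on $L_j$ for all $j\in J$. Both $\bar G$ and $H$ have $x$-degree less than $2d_x$ and $y$-degree less than $\bar d$.

We claim that $h'=dh/dx$ is nonzero on $L_j$ for $j\in J$. Indeed, $h$ is a root of the nonzero polynomial $\Res_y(F_j,ZH-\bar G)\in\kp[x,Z]$, whose $x$-degree is less than $3d_xd$. Let $\Psi$ be its irreducible factor with $\Psi(x,h)=0$. Since $h$ is transcendental, $\Psi$ involves $x$, and $\Psi_x\ne0$ by the assumption on $p$. Hence $\Psi_x(x,h)\ne0$, and the claim follows from $\Psi_x+\Psi_Zh'=0$.

On these fields we have $h'=\Delta/(H^2\bar F_y)$, where
$$
\Delta=(\bar G_xH-\bar GH_x)\bar F_y-(\bar G_yH-\bar GH_y)\bar F_x .
$$
Here $\deg_x\Delta<5d_x$ and $\deg_y\Delta\le3\bar d$. By the claim, $\Res_y(\bar F,\Delta)$ is nonzero, and its degree is less than $8d_x\bar d$. On the other hand, $h'$ vanishes to order at least $N-t\ge8d_x$ at each $P_i$. So $\Delta$ has $x$-adic valuation at least $8d_x$ at each of the $\bar d$ roots of $\bar F$, and $x^{8d_x\bar d}$ divides the resultant. This is a contradiction.
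\end{proof}

\begin{cor}\label{cor:large}
Given the factorization of $F(0,y)$ into $s$ irreducible factors, we can factor $F$ by a Las Vegas algorithm with $\Ot(d_xd+s^\omega)$ operations, and deterministically with $\Ot(sd_xd)$ operations.
\end{cor}

\begin{proof}
\emph{Las Vegas algorithm.} Take $t=s$. Let $B^0$ be such that the rank $k$ of $\Phi_{B^0}$ is maximal. By \eqref{eq:true}, $k\le s-\rho<t$. Let $\mu\in\ker\Phi_{B^0}$. Following Flanders \cite{Fl}, we show that $\Phi_B\mu$ lies in the image of $\Phi_{B^0}$ for all $B$. Otherwise, choose $u_1,\dots,u_k$ with independent images under $\Phi_{B^0}$. The $k+1$ vectors $\Phi_{B^0+\lambda B}u_1,\dots,\Phi_{B^0+\lambda B}u_k,\Phi_B\mu$ are independent for $\lambda=0$, hence for some $\lambda\ne0$. Since $\Phi_{B^0+\lambda B}\mu=\lambda\Phi_B\mu$, this contradicts maximality.

Proposition \ref{prop:large} now gives $\ker\Phi_{B^0}=W$, so $k=s-\rho$. Some minor of order $k$ of $\Phi_B$ is thus a nonzero polynomial of degree $k<d$ in the coefficients of $B$. Draw these coefficients from a set of $4d_xd$ elements. By the Schwartz--Zippel lemma, $\ker\Phi_B=W$ with probability at least $3/4$.

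We compute $\Phi_B$ by Lemma \ref{lem:fiber}(1), and its kernel with $\Oc(s^\omega)$ operations. We accept if the reduced echelon basis describes a partition which passes the test of Lemma \ref{lem:fiber}(2), and draw again otherwise. The kernel always contains $W$. So an accepted factorization has at least $\rho$ nonconstant factors, and they are irreducible.

\emph{Deterministic algorithm.} Take $t=1$, and let
$$
G_\mu=\sum_vx^NT_\mu(E_v/x^N)\,y^v=\sum_i\mu_i\,(F/\F_i)\,\partial_y\F_i\bmod x^N .
$$
By \eqref{eq:true} and Proposition \ref{prop:large}, $\mu\in W$ if and only if $\Phi_B\mu=0$ for all $B$, that is, if and only if $\deg_xG_\mu\le d_x$. One $G_\mu$ costs $\Ot(d_xd)$ by a subproduct tree. Computing it for the $s$ canonical vectors gives all the equations of $W$ explicitly.

We maintain a basis of a space containing $W$, starting with the canonical basis of $\kp^s$. Take an unmarked basis vector $\mu$ and compute $G_\mu$. If $\mu\in W$, mark it. Otherwise we have found an equation of $W$ that $\mu$ violates. Subtract multiples of $\mu$ from the other unmarked vectors so that they satisfy this equation, and discard $\mu$. Each step costs $\Ot(d_xd)+\Oc(s^2)$, and after $s$ steps we have a basis of $W$. We conclude by Lemma \ref{lem:fiber}(2).
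\end{proof}

\subsection{Finite fields}\label{ssec:frob}
Let now $\kp=\fp_q$, let $Q$ be any admissible polynomial, and take $M=t=s$. In small characteristic, the function $h$ of Proposition \ref{prop:dicho} may be a nonconstant $p$-th power. We exclude this by testing $h^p=h$ on random fibers.

Call $\xi\in\kp$ \emph{good} if $F(\xi,y)$ is separable of degree $d$ and coprime to $Q(\xi,y)$. In that case $\xi$ is not a root of any $\pi_i$. Moreover $z_B$ specializes to an element $z_B(\xi)$ of the \'etale algebra $\ap_\xi=\kp[y]/(F(\xi,y))$, and specialization commutes with the trace. The $E_v(\xi,y)$ form a basis of $\ap_\xi$. So, for distinct good points $\xi_1,\dots,\xi_s$, interpolation shows that
\begin{equation}\label{eq:iso}
\Bc\longrightarrow\ap_{\xi_1}\times\dots\times\ap_{\xi_s},\qquad B\longmapsto(z_B(\xi_l))_l
\end{equation}
is bijective. Given $B\in\Bc$, define $B'\in\Bc$ by $z_{B'}(\xi_l)=z_B(\xi_l)^p$ for all $l$. Let $W'$ be the space of all $\mu\in\fp_p^s$ such that
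\begin{equation}\label{eq:system}
\Phi_B\mu=\Phi_{B'}\mu=0,\qquad T_\mu(z_{B'})(\xi_l)=T_\mu(z_B)(\xi_l)^p\quad(1\le l\le s).
\end{equation}
These are $3s$ equations with coefficients in $\kp$. They are $\fp_p$-linear because $\mu_i^p=\mu_i$.

\begin{prop}\label{prop:frob}
We always have $W\cap\fp_p^s\subset W'$. Let $D\ge2$ bound $d_x$, $N$ and the total degree of $Q$, and suppose that $q\ge p^2D^{\kappa_0}$ for a large enough absolute constant $\kappa_0$. Draw $\xi_1,\dots,\xi_s\in\kp$ and $B\in\Bc$ uniformly and independently. With probability at least $1/2$, the $\xi_l$ are good and distinct, and $W'=W\cap\fp_p^s$.
\end{prop}

\begin{proof}
Write $\beta_l=z_B(\xi_l)$ and let $\Tr_l$ be the trace of $\ap_{\xi_l}$ over $\kp$. It commutes with $p$-th powers. If $\mu\in W\cap\fp_p^s$, then $c_\mu^p=c_\mu$, so $\Tr_l(c_\mu\beta_l^p)=\Tr_l(c_\mu\beta_l)^p$. Together with \eqref{eq:true}, this gives $\mu\in W'$.

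By B\'ezout's theorem, the integer $s$, the degree of the product $\Pi$ of the distinct $\pi_i$, and the number of points that are not good are all $D^{\Oc(1)}$. So the event $\mathcal G$ that the $\xi_l$ are good and distinct has probability at least $3/4$. Fix $\mu\in\fp_p^s\setminus W$. It suffices to show that
\begin{equation}\label{eq:proba}
\Pr(\mathcal G\text{ and }\mu\in W')\le(4p)^{-s},
\end{equation}
since the sum over all $\mu$ is then at most $1/4$.

If $B\mapsto\Phi_B\mu$ is surjective, then $\Phi_B\mu=0$ has probability $q^{-s}$ and we are done. Otherwise take $b$ and $h$ as in Proposition \ref{prop:dicho}. They depend on $\mu$, but not on the random choices. We have $h^p\ne h$: otherwise $h$ would be constant on each $L_j$, and $h(P_i)=\mu_i$ would give $\mu\in W$.

By \eqref{eq:h}, we have $h=G/H$ with $H=b\,\Pi^NF_y$, and with $G,H\in\kp[x,y]$ of total degree $D^{\Oc(1)}$. Some $F_j$ does not divide $G^p-GH^{p-1}$. Let $X\subset\kp$ be the set of roots of the nonzero polynomial $b\Res_y(F_j,G^p-GH^{p-1})$. It has at most $pD^{\Oc(1)}$ elements. For a good $\xi\notin X$, the function $h$ specializes to $h(\xi)\in\ap_\xi$, and $h(\xi)^p\ne h(\xi)$.

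Suppose that $\mathcal G$ holds and $\mu\in W'$. Proposition \ref{prop:dicho}(3) applies to both $B$ and $B'$, so \eqref{eq:system} gives
$$
\Tr_l\big(\beta_l^p\,(h(\xi_l)-h(\xi_l)^p)\big)=0\qquad\text{whenever }\xi_l\notin X.
$$
Given the $\xi_l$, the $\beta_l^p$ are uniform and independent, by \eqref{eq:iso} and because Frobenius is bijective on $\ap_{\xi_l}$. The trace form is nondegenerate, so these conditions are independent and each has probability $1/q$. Averaging over the $\xi_l$ bounds the probability in \eqref{eq:proba} by $((|X|+1)/q)^s\le(4p)^{-s}$.
\end{proof}

\section{Almost linear factorization over finite fields}\label{sec:finite}

Let $\kp=\fp_q$. We fix an integer $d_y$ with $d\le d_y\le d_x$ and put $\delta=d_xd_y$. We assume that $q\ge p^2(2\delta)^\kappa$ for a large enough absolute constant $\kappa$, and that
\begin{equation}\tag{H}
F(0,y)\text{ is separable of degree }d,\qquad\deg f_d=\deg_xF.
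\end{equation}
These conditions pass to the divisors of $F$. The last one implies that $y$ is regular at all infinite places. We set
$$
a=\lceil d_x/d_y\rceil,\qquad e=\lfloor d_y/\delta^{2/5}\rfloor .
$$
If $e<3$, the line $x=0$ carries fewer than $3\delta^{2/5}$ points and will do as an auxiliary curve. Until Subsection \ref{ssec:algo} we assume $e\ge3$. Since $ad_y\le2d_x$ and $d_y\le\delta^{1/2}$, we have
\begin{equation}\label{eq:sizes}
d_y/e\le2\delta^{2/5},\qquad ad_ye\le2\delta^{3/5},\qquad ae^2\le2\delta^{1/5},\qquad e\le\delta^{1/10}.
\end{equation}
Give the monomial $x^uy^v$ the weighted degree $u+av$, and let $\Pc_k$ be the space of polynomials of weighted degree at most $ak$. Then $F\in\Pc_{2d_y}$ and
$$
\dim\Pc_k=ak(k+1)/2+k+1 .
$$

\subsection{Removing the small factors}

\begin{lem}\label{lem:small}
Given the factorization of $F(0,y)$, a Las Vegas algorithm computes all irreducible factors of $F$ lying in $\Pc_e$, and the cofactor of their product, with $\Ot(\delta)$ operations in $\kp$.
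\end{lem}

\begin{proof}
Let $n=2ae^2+1\ge\dim\Pc_e$. For each local factor $\F_i$, solve the linear system
$$
G\in\Pc_e,\qquad G\equiv0\bmod(x^n,\F_i).
$$
It has $n\deg_y\F_i$ equations and at most $n$ unknowns. By \eqref{eq:sizes}, all these systems together cost $\Ot(d_yn^{5/2})\subset\Ot(\delta)$. If there is a nonzero solution, let $G_i$ be the one with the smallest leading monomial for the lexicographic order, and with leading coefficient $1$.

Let $F_j$ be the factor divisible by $\F_i$. Suppose that $F_j\in\Pc_e$. For any solution $G$, the resultant $\Res_y(F_j,G)$ has degree less than $n$ and is divisible by $x^n$. So $F_j$ divides $G$, and $G_i=F_j$ up to a constant. In general, $G_i$ is either $F_j$ or coprime to $F$. Indeed, if $F_j$ divides $G_i$ then $F_j\in\Pc_e$. Any other factor of $F$ is invertible modulo $(x^n,\F_i)$, so it cannot divide $G_i$, by minimality.

Draw $\xi\in\kp$ with $f_d(\xi)\ne0$, and keep the $G_i$ for which $G_i(\xi,y)$ and $F(\xi,y)$ are not coprime. This costs $\Ot(\delta)$. Every true factor is kept. Another $G_i$ is kept only if $\xi$ is a root of $\Res_y(F,G_i)\ne0$, which has probability $\delta^{\Oc(1)}/q$. Remove the duplicates, and check that the degrees of the product do not exceed those of $F$ and that it divides $F$. If not, draw $\xi$ again.
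\end{proof}

\subsection{A random curve has few points on $F$}

\begin{defi}
Let $Q\in\Pc_e$ and $R=\Res_y(F,Q)$. We say that $Q$ is \emph{transverse} if its coefficients of $x^{ae}$ and $y^e$ are nonzero, $R$ is squarefree, $R(0)\ne0$, and $F_y$ vanishes at no common zero of $F$ and $Q$.
\end{defi}

\begin{lem}\label{lem:transverse}
A transverse $Q$ is admissible of weight $ae$. We have $\kp[x,y]/(F,Q)=\kp[x]/(R)$ and $\deg R\le2ad_ye$, and the zeros of $Q$ are in bijection with the irreducible factors $\pi_i$ of $R$. A uniformly random $Q\in\Pc_e$ is transverse with probability at least $3/4$.
\end{lem}

\begin{proof}
As $y$ is regular at the infinite places, the value of $Q/x^{ae}$ there is the coefficient of $x^{ae}$ in $Q$. This gives condition (a), and also $\deg R=e\deg_xF+aed\le2ad_ye$. Up to a constant, $R$ is the determinant of multiplication by $F$ on the free $\kp[x]$-module $\kp[x,y]/(Q)$. Since $R$ is squarefree, the cokernel is isomorphic to $\kp[x]/(R)$ as a module, hence as an algebra. The leading coefficient of $Q$ in $y$ is constant, so $y$ is regular at every finite zero of $Q$. Such a zero is thus centered at a point of the scheme $F=Q=0$. The curve $F=0$ is smooth at this point and the scheme is reduced, which gives condition (b) and the bijection.

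A random $Q$ vanishes at a given point of $\bar\kp^2$ with probability at most $1/q$. It has to avoid the $\delta^{\Oc(1)}$ points where $F=xF_y=0$, and two of its coefficients have to be nonzero. It remains to consider the discriminant of $R$, a polynomial of degree $\delta^{\Oc(1)}$ in the coefficients of $Q$. By the Schwartz--Zippel lemma, it is enough to check that it is not identically zero.

Work over $\bar\kp$. The pairs of distinct points of $F=0$ with the same abscissa form a family of dimension at most one. So do the smooth points with their tangent directions. Each member of either family imposes two independent conditions on $Q$, because $1,x,y\in\Pc_e$. Hence a general $Q$ meets $F=0$ transversally, at smooth points with distinct abscissas, and its resultant is squarefree.
\end{proof}

\begin{prop}\label{prop:few}
There is an absolute constant $\kappa_1$ with the following property. If $F$ has no irreducible factor in $\Pc_e$, then with probability at least $1/2$, a uniformly random $Q\in\Pc_e$ is transverse and has $s\le\kappa_1\delta^{2/5}\log\delta$ zeros.
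\end{prop}

\begin{proof}
Every $F_j$ has weighted degree greater than $ae$, so $\rho\le2d_y/e$. Let $k_0=\lfloor e/3\rfloor$ and $\ell_0=\dim\Pc_{k_0}\ge ae^2/30$. A transverse $Q$ has at most $\deg R/\ell_0\le60d_y/e$ zeros of degree at least $\ell_0$. Its other zeros belong to the set $\Sigma$ of smooth closed points of the affine curve $F=0$ which have degree less than $\ell_0$, and whose residue field is generated by $x$.

For $P\in\Sigma$, let $\rk P\le\deg P$ be the dimension of the image of $\Pc_e$ in the residue field. The expected number of points of $\Sigma$ at which $Q$ vanishes is $\sum_{P\in\Sigma}q^{-\rk P}$. We will show that
\begin{equation}\label{eq:expect}
\sum_{P\in\Sigma}q^{-\rk P}\le2\rho(1+\ln\ell_0)+1 .
\end{equation}
The proposition then follows from Markov's inequality, Lemma \ref{lem:transverse} and \eqref{eq:sizes}.

\smallskip
\emph{Points with $\rk P=\deg P$.} Let $\fp_{q^f}$ be the full constant field of $L_j$. The genus $g$ of $L_j$ is $\delta^{\Oc(1)}$, and the degree over $\fp_q$ of any place is a multiple $f\ell$ of $f$. By the Hasse--Weil bound \cite[Chapter 5]{St}, the number of places of degree $f\ell$ is at most
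$$
(q^{f\ell}+1+2gq^{f\ell/2})/\ell\le2q^{f\ell}/\ell .
$$
So each $L_j$ contributes at most $\sum_{\ell<\ell_0}2/\ell\le2(1+\ln\ell_0)$ to \eqref{eq:expect}.

\smallskip
\emph{Points with $\rk P<\deg P$.} Let $k$ be minimal such that a nonzero element of $\Pc_k$ vanishes at $P$. Then $1\le k\le k_0$, since $\deg P<\ell_0$. For $0\le u\le a(e-k+1)$, let $U_u$ be the image of
$$
\Pc_{k-1}+x\Pc_{k-1}+\dots+x^u\Pc_{k-1}\subset\Pc_e
$$
in the residue field. By minimality, $\dim U_0=\dim\Pc_{k-1}$. If $U_{u+1}=U_u$, then $U_u$ contains $1$ and is stable under multiplication by $x$. It is then the whole residue field, contrary to $\rk P<\deg P$. So the chain is strictly increasing, and
$$
\rk P\ge\dim\Pc_{k-1}+a(e-k+1)=\dim\Pc_k+a(e-2k+1)-1\ge\dim\Pc_k+1 .
$$
Every nonzero element of $\Pc_k$ is coprime to $F$ by hypothesis, so it vanishes at no more than $\delta^{\Oc(1)}$ points of $\Sigma$. There are thus at most $\delta^{\Oc(1)}q^{\dim\Pc_k}$ points with a given $k$. Summing over $k$, the total contribution is at most $\delta^{\Oc(1)}/q\le1$.
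\end{proof}

\subsection{Computing along the curve}
We use three results of Kedlaya and Umans \cite[Sections 7 and 8]{KU}, valid for any fixed $\eps>0$.
\begin{enumerate}[(K1)]
\item A polynomial of degree $n$ in $\fp_q[x]$ can be factored by a Las Vegas algorithm with $\Oc(n^{3/2+\eps}\log^{2+\eps}q)$ bit operations.
\item Fix $k$. Let $G\in\fp_q[X_1,\dots,X_k]$ have partial degrees less than $n$, let $g_1,\dots,g_k,H\in\fp_q[x]$ have degree at most $\ell$, and suppose $q\ge(n\ell)^2$. Then $G(g_1,\dots,g_k)\bmod H$ can be computed with $\Oc((n^k+\ell)^{1+\eps}\log^{1+\eps}q)$ bit operations.
\item Let $\deg H=\ell$ and $g\in\fp_q[x]/(H)$, and let $\lambda$ be a linear form on this algebra, given on the monomial basis. Then $\lambda(g^v)$ can be computed for all $v<\ell$ with $\Oc(\ell^{1+\eps}\log^{1+\eps}q)$ bit operations.
\end{enumerate}
We say that a cost is \emph{almost linear} if it can be made $\Oc(\delta^{1+\eps}\log^{2+\eps}q)$ bit operations for any fixed $\eps>0$.

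Suppose that $G\in\kp[x,y]$ has a dense size $\Ot(\delta)$, and that $Y,H\in\kp[x]$ have degree $\Ot(\delta)$. Then $G(x,Y)\bmod H$ has almost linear cost. Indeed, write the exponents of $x$ and $y$ in base $n=\lceil\delta^\eps\rceil$. This expresses $G$ as a polynomial in $k=\Oc(1/\eps)$ variables $x^{n^i},y^{n^i}$, with partial degrees less than $n$ and $n^k=\Ot(n^2\delta)$. So (K2) applies.

\begin{lem}\label{lem:points}
Given $Q\in\Pc_e$, we can decide in almost linear time whether it is transverse. If it is, we can also compute $R$, its factors $\pi_i$, and the class $Y\in\kp[x]/(R)$ of $y$.
\end{lem}

\begin{proof}
Check the two coefficients and make $Q$ monic in $y$. Division by $Q$ does not increase the weighted degree. So the remainders of $F$ and $F_y$ can be computed modulo $x^{2ad_y+1}$, with $\Ot(\delta)$ operations. They have $y$-degree less than $e$ and size $\Oc(\delta^{3/5})$. We get $R$ from $Q$ and the first remainder by evaluation and interpolation, with $\Ot(e\,\delta^{3/5})\subset\Ot(\delta^{7/10})$ operations. Since $\deg R=\Oc(\delta^{3/5})$, factoring $R$ by (K1) is within the bound. If $R$ is squarefree, a gcd over each field $\kp[x]/(\pi_i)$ gives $y-Y$ and lets us test $F_y$, again with $\Ot(\delta^{7/10})$ operations in total.
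\end{proof}

Let now $Q$ be transverse with $s\le\kappa_1\delta^{2/5}\log\delta$, and take
$$
M=t=s,\qquad N=\lceil d_y/e\rceil+2s .
$$
Then \eqref{eq:param} holds with $m=ae$. The important point is that $\deg R^N=\Ot(\delta)$, by \eqref{eq:sizes}.

\begin{lem}\label{lem:along}
The following tasks have almost linear cost.
\begin{enumerate}
\item Given $B\in\Bc$, compute all the $T_i(z_B)$.
\item Given the factorization of $F(0,y)$ and the partition of the $P_i$ into components, compute the partition of the local factors into components.
\end{enumerate}
\end{lem}

\begin{proof}
Lift $Y$ by Newton iteration to a root of $F$ modulo $R^{N+1}$. This takes $\Oc(\log N)$ compositions of the kind just described. Then $Q(x,Y)=RU$, where $U$ is known and invertible modulo $R^N$. The completion of $\ap$ at $P_i$ is that of $\kp(x)$ at $\pi_i$, with $y$ sent to the root that $Y$ approximates. Hence, for any $G\in\kp[x,y]$, the $T_i(G/Q^N)$ are the terms of the partial fraction decomposition of
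$$
\frac{G(x,Y)\,U^{-N}\bmod R^N}{R^N}.
$$
Taking $G=\sum_vB_vE_v$, whose size is $\Oc((d_x+s)d)\subset\Oc(\delta)$, proves (1).

For (2), give distinct labels in $\kp$ to the components, and let $\mu\in W$ be the vector of labels. Let $v<d$. At a finite pole $P$ of $y$ we have $\ord_PQ=e\ord_Py$, and $Ne\ge d$. So $y^v/Q^N$ has no finite pole outside the $P_i$, and it vanishes at the infinite places. Lemma \ref{lem:residue} gives
$$
\Tr(c_\mu y^v/Q^N)=\frac{\tilde\mu\,U^{-N}Y^v\bmod R^N}{R^N},
$$
where $\tilde\mu\equiv\mu_i\bmod\pi_i^N$ for all $i$. The value $\theta_v$ of this function at $x=0$ is $\lambda(Y^v)$, for a linear form $\lambda$ on $\kp[x]/(R^N)$ which does not depend on $v$. We get $\lambda$ on the monomial basis by one transposed modular product, in softly linear time \cite{BLS}. Then (K3) gives all the $\theta_v$.

The point $0$ is good, and $\theta_v$ is the trace of $\gamma y^v$ in $\ap_0$, where $\gamma$ is the specialization of $c_\mu/Q^N$. By Lagrange interpolation, $\gamma F_y(0,y)$ is the polynomial part of $F(0,y)\sum_{v<d}\theta_vy^{-v-1}$. We thus obtain $\gamma$, and then the specialization of $c_\mu$ in $\ap_0$. Its remainder modulo $\F_i(0,y)$ is the label of the component of $\F_i$.
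\end{proof}

\subsection{The algorithm}\label{ssec:algo}
We no longer assume $e\ge3$. The integers $d_x,d_y,a,e$ keep their values when $F$ is replaced by a divisor.

\medskip
\noindent\textbf{Algorithm} \texttt{Factor}($F$).

\noindent\emph{Input:} $F\in\fp_q[x,y]$ primitive, satisfying (H), with $q\ge p^2(2\delta)^\kappa$.

\noindent\emph{Output:} the irreducible factors of $F$.
\begin{enumerate}[1.]
\item Factor $F(0,y)$.
\item If $e<3$, let $s$ be the number of factors, set $Q=x$ and $N=d_x+2s$, and go to step 5.
\item Output the factors of $F$ in $\Pc_e$ and replace $F$ by their cofactor. Stop if it is constant.
\item Draw $Q\in\Pc_e$ until it is transverse with $s\le\kappa_1\delta^{2/5}\log\delta$. Set $N=\lceil d_y/e\rceil+2s$.
\item Draw distinct good points $\xi_1,\dots,\xi_s$ and a vector $B$, and compute the reduced echelon basis of the space $W'$ defined by \eqref{eq:system}.
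\item If this basis describes a partition of the $P_i$, deduce a partition of the local factors: directly if $Q=x$, and by Lemma \ref{lem:along}(2) otherwise.
\item If Lemma \ref{lem:fiber}(2) yields a factorization of $F$ into $\dim W'$ nonconstant factors, output them and stop. In all other cases, go back to step 5.
\end{enumerate}

\begin{prop}\label{prop:algo}
Algorithm \emph{\texttt{Factor}} is correct, and its expected cost is almost linear.
\end{prop}

\begin{proof}
The polynomial $Q$ is always admissible, so $\dim W'\ge\rho$ by Proposition \ref{prop:frob}. Hence the factors accepted at step 7 are irreducible. Each of the two loops succeeds with probability at least $1/2$, by Propositions \ref{prop:few} and \ref{prop:frob}.

Step 1 is almost linear by (K1), since $d\le\delta^{1/2}$. Steps 3, 4, 6 and 7 are covered by Lemmas \ref{lem:small}, \ref{lem:points}, \ref{lem:along} and \ref{lem:fiber}. In step 5 we have $s=\Ot(\delta^{2/5})$, whichever $Q$ is used. We evaluate $F$, $Q$ and $B$ at the $\xi_l$, and compute $Q^Nz_B(\xi_l)^p$ in each $\ap_{\xi_l}$. The coordinates of an element $\gamma\in\ap_\xi$ in the basis $E_v(\xi,y)$ are the coefficients of $y^{-v-1}$ in the expansion of $\gamma/F(\xi,y)$. So we get $B'$ by interpolation, with $\Ot(\delta+sd\log p)$ operations in $\kp$ altogether.

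Lemma \ref{lem:fiber}(1) or Lemma \ref{lem:along}(1) then gives the $T_i(z_B)$ and $T_i(z_{B'})$, whose total size is $\Ot(\delta)$. Expanding them at infinity, evaluating them at the $\xi_l$ and taking $p$-th powers costs $\Ot(\delta+s^2\log p)$ operations. Over $\fp_p$, the system \eqref{eq:system} has $s$ unknowns and $3s\log_pq$ equations. Solving it takes $\Oc(s^{5/2}\log_pq)\subset\Ot(\delta\log_pq)$ operations in $\fp_p$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let now $F\in\kp[x,y]$ be arbitrary, with $V>0$. We first make two known reductions.

\subsection{Reduction to a dense separable polynomial}
By \cite[Theorem 1.2]{BL}, one can compute an affine automorphism of $\zp^2$ which sends the support of $F$ into a rectangle with at most nine times as many lattice points as $N(F)$. This preserves the factorization up to monomials. By Pick's formula, $N(F)$ has at most $2V+2\le6V$ lattice points. We may therefore assume that $F$ is not divisible by $x$ or $y$, and has bidegree $(d_x,d_y)$ with
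$$
w\le d_y\le d_x,\qquad\delta=d_xd_y<54V .
$$
The polygon lies in this rectangle and in a strip of lattice width $w$, so $V\le wd_x$ and $d_y<54w$. We divide $F$ by its content $F_0\in\kp[x]$, whose degree is at most $d_x=\Oc(V/w)$.

Next we use the separable decomposition \cite[Propositions 8 and 9]{Le08}. If $\kp$ has at least $4d_xd_y$ elements, a primitive $F$ can be written as
\begin{equation}\label{eq:sep}
F=\prod_iG_i(x,y^{q_i})^{m_i},
\end{equation}
where the $G_i$ are primitive and separable in $y$, the $G_i(x,y^{q_i})$ are pairwise coprime, and each $q_i$ is $1$ or a power of $p$. This takes $\Ot(d_xd_y)$ operations by a Las Vegas algorithm, or $\Ot(d_xd_y^2)$ deterministically. Note that $\sum_i\deg_yG_i\le d_y$.

\subsection{Proof of Theorem \ref{thm:general}}
We have $p=0$ or $p>4d_xd_y$, so all $q_i$ equal $1$. Let $G$ be one of the $G_i$, of degree $d$ in $y$. The polynomial $\Res_y(G,G_y)$ has fewer than $2d_xd$ roots, and for any other $x_0\in\kp$ the polynomial $G(x_0,y)$ is separable of degree $d$. We find such an $x_0$ by random trials with $\Ot(d_xd)$ operations, or by computing the resultant with $\Ot(d_xd^2)$ operations. We shift $x$ by $x_0$, factor $G(0,y)$ and apply Corollary \ref{cor:large}, with $s\le d$. Summing over $i$ gives the costs $\Ot(d_xd_y+d_y^\omega)$ and $\Ot(d_xd_y^2)$. As $d_xd_y=\Oc(V)$ and $d_y=\Oc(w)$, the theorem follows. \hfill$\square$

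\subsection{Proof of Theorem \ref{thm:finite} and Corollary \ref{cor:dense}}
After removing the content, let $\kp$ be the smallest extension of $\fp_q$ with at least $p^2(2\delta)^\kappa$ elements. Then $\log|\kp|=\Oc(\log q+\log\delta)$. If $\kp\ne\fp_q$, then $\kp$ has degree $\Oc(\log(2\delta))$ over $\fp_p$, so constructing it and embedding $\fp_q$ fit in the bound. Compute \eqref{eq:sep} over $\kp$.

Let $G$ be one of the $G_i$. Draw $x_1\in\kp$ which is not a root of its leading coefficient in $y$, and replace $G$ by $x^{\deg_xG}G(x_1+1/x,y)$. This gives the second condition of (H), and a random shift of $x$ then gives the first. Both changes preserve primitivity and the factorization pattern, and they are performed and undone in softly linear time. Now run \texttt{Factor} on $G$, with the degree bounds $d_x$ and $\deg_yG$. By Proposition \ref{prop:algo}, the total cost over all $i$ is almost linear.

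If $H$ is an irreducible factor of $G_i$, the roots of $H(x,y^{q_i})$ are conjugate over $\kp(x)$ and have multiplicity $q_i$. So $H(x,y^{q_i})=\tilde H^m$, where $\tilde H$ is irreducible and $m$ divides $q_i$. Since $\kp$ is perfect, $m$ is the largest power of $p$ dividing all the exponents of $H(x,y^{q_i})$. We get $\tilde H$ with $\Oc(\log|\kp|)$ operations per coefficient. This gives the factorization of $F$ over $\kp$.

Finally, normalize the factors, sort them into orbits under the $q$-th power map on coefficients, and multiply the members of each orbit. The factors have total size $\Oc(\delta)$, so this takes $\Ot(\delta\log q)$ operations in $\kp$. As $\delta=\Oc(V)$, Theorem \ref{thm:finite} is proved.

If $F$ has total degree $n$, then $V\le n^2/2$. The degree of $F_0$ is the lattice length of a Minkowski summand of $N(F)$, so it is at most $n$ and (K1) factors $F_0$ within the bound. If $V=0$, then $F$ is univariate of degree at most $n$ after a monomial change of coordinates, and (K1) applies directly. This proves Corollary \ref{cor:dense}. \hfill$\square$

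\end{document}
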